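# Characters of simple locally finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which infinite simple locally finite groups $G$ have a non-trivial character, i.e. a normalized positive definite class function which is not a convex combination of the constant and the regular character. This is Zalesskii's Problem 12.28 in the Kourovka Notebook. We prove that such a character exists if and only if $G$ has a non-trivial invariant random subgroup. For countable $G$ this means that $G$ is an almost diagonal limit of finite permutation groups. Groups of $1$-type always have non-trivial characters, groups of $p$-type never do, and for groups of $\infty$-type both cases occur.

We also show that if $G$ is not finitary and is locally a direct product of finite simple groups, then every character of $G$ comes from an invariant random subgroup.

*Mathematics Subject Classification:* Primary 20C32, 20F50.

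*Keywords:* Locally finite group, Kegel cover, character rigidity, invariant random subgroup, finitary group.

## 1. Introduction

The normalized positive definite class functions on a finite group are the convex combinations of the functions $\chi/\chi(1)$, where $\chi$ is an irreducible character. On an infinite group such functions are themselves called characters, and the extreme ones classify the factor representations of finite type. Two characters are always present: the constant function $1$ and the regular character $\delta$, which vanishes away from the identity. An infinite simple group may have no characters beyond their convex combinations. Zalesskii asked for a classification of the infinite simple locally finite groups which do have further characters [KN, Problem 12.28].

The answer is known for several families. Infinite groups of Lie type have no further characters, while the infinite alternating group and $SL(\infty,q)$ have many [Th], [S]. Diagonal limits of alternating groups were treated in [LP2], and a large class of limits of products of symmetric groups in [DuM]. Vershik [V] proposed to look for characters among the functions $g\mapsto\mu\{H: g\in H\}$, where $\mu$ is an invariant random subgroup. The work closest to ours carries out this proposal for direct limits of finite alternating groups. Thomas and Tucker-Drob [TT] found their invariant random subgroups, and Thomas [T] proved that these give all indecomposable characters, except for $\mathrm{Alt}(\mathbb N)$. However, a simple locally finite group need not be a limit of finite simple groups, or of products of them, and to our knowledge the general case has remained open. The parallel problem for ideals of the group algebra in characteristic zero was completed in [LP1].

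Our approach has a parallel in the work of Penkov and Serganova on locally simple Lie algebras. They prove that a non-trivial integrable module with integrable dual exists only for diagonal Lie algebras, and that the dual can also have finite Loewy length only for finitary ones [PS, Proposition 4.3 and Theorem 5.8]. Their idea is to turn a property of the limit module into a bound which holds at all finite stages, and then to restrict to a sum of many simple factors. There a simple module is a tensor product, and the bound allows only boundedly many factors to contribute. Permuting the factors then forces finitarity. For groups the uniform bound is $|\chi(g)|\geq\varepsilon\chi(1)$. The tensor factors come from the generalized Fitting subgroup of a primitive linear group.

The first main result, Theorem 5.2, says that $G$ has a non-trivial character exactly when it has a non-trivial invariant random subgroup. The latter is a condition on the finite permutation actions of the finite subgroups of $G$, and we call the groups satisfying it almost diagonal. The second, Theorem 6.1, decides this condition for groups of $1$-type and of $p$-type. For groups of $\infty$-type the answer is the criterion itself rather than a list, and Example 6.3 shows that it depends on how the finite subgroups are embedded in each other. Finally, Theorem 5.3 extends Thomas's realization of characters to all simple non-finitary limits of products of quasi-simple groups, with arbitrary embeddings. The proofs use the classification of finite simple groups.

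## 2. Basic definitions

Throughout, $G$ is an infinite simple locally finite group of any cardinality. A *character* of $G$ is a positive definite class function $\tau:G\to\mathbb C$ with $\tau(1)=1$. The characters form a compact convex set under pointwise convergence, and its extreme points are called *indecomposable*. A character is *non-trivial* if it is not a convex combination of $1$ and $\delta$. Equivalently, it is not constant on $G\setminus\{1\}$.

For an ordinary character $\chi$ of a finite group we put $\hat\chi=\chi/\chi(1)$. If $g$ permutes a finite set $Y$, then $\mathrm{fix}(g,Y)$ is the proportion of fixed points, and the *support* of $g$ is the number of moved points. The support of an element of $GL(W)$ or $PGL(W)$ is the least codimension of an eigenspace over the algebraic closure. The group $G$ is *finitary* if it has a faithful linear representation, over some field, in which every $g-1$ has finite rank. In particular, linear groups are finitary.

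An *exhaustion* of $G$ is a family $(L_i)_{i\in I}$ of finite subgroups, with an ultrafilter on $I$, such that each $g\in G$ lies in $L_i$ for almost all $i$. The words "almost all", "bounded" and "limit" refer to this ultrafilter. If we choose for every finite subgroup a finite subgroup containing it, we obtain an exhaustion. The next lemma is standard; for the use of ultraproducts see [H].

**Lemma 2.1.** *Let $(L_i)$ be an exhaustion and let $\varphi_i:L_i\to X_i$ be homomorphisms.*

*a) Either the kernels form an exhaustion, or every $g\neq1$ satisfies $\varphi_i(g)\neq1$ for almost all $i$. We call the family $(\varphi_i)$ trivial or faithful accordingly.*

*b) If the $X_i$ are solvable, the family is trivial.*

*Assume now that $G$ is not finitary and that the family is faithful.*

*c) If $X_i=\mathrm{Sym}(\Omega_i)$, $GL(W_i)$ or $PGL(W_i)$, then the support of $\varphi_i(g)$ tends to infinity for every $g\ne1$.*

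*d) If the $X_i$ are finite simple groups, then almost all are alternating or almost all are classical. The support of every $g\neq1$ in the natural representation tends to infinity.*

*Proof.* a) The elements killed by almost all $\varphi_i$ form a normal subgroup.

b) Otherwise $G$ is locally solvable. By Mal'cev's theorem a simple locally solvable group is finite, see [KW].

c) By using permutation matrices and b), we reduce to $PGL(W_i)$ over algebraically closed fields. Then $G$ embeds in $PGL(W)$, where $W$ is the ultraproduct of the $W_i$. If $\dim W<\infty$, the action on $\mathrm{End}\,W$ shows that $G$ is linear. Otherwise the finitary linear group of $W$ embeds in $PGL(W)$ as a normal subgroup. If it contains some $g\neq1$ of $G$, it contains $G$.

d) We have $|X_i|\to\infty$. The exceptional groups of Lie type have faithful projective representations of bounded dimension, so the claim follows from c). $\square$

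The maps $\varphi_i$ can be chosen independently for each $i$. Hence the lemma holds uniformly when several maps are available: one applies it to the least favourable choice.

A *Kegel cover* of $G$ is a set of pairs $(L,N)$, with $L$ a finite subgroup and $N$ a maximal normal subgroup of $L$, such that every finite subgroup $F$ satisfies $F\subset L$ and $F\cap N=1$ for some pair. The groups $L/N$ are its *factors*. Kegel covers exist [KW]. Each gives an exhaustion with a faithful family of surjections onto its factors.

A non-finitary group is of *$1$-type* if every Kegel cover has an alternating factor. It is of *$p$-type* if every Kegel cover has a classical factor in characteristic $p$. The group $G$ is of *$\infty$-type* if it has a Kegel cover with factors in $\mathcal S$ whenever $\mathcal S$ is a class of finite simple groups into whose members all finite groups embed.

We use the following published results.

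**(A)** [H] If $G$ is finitary, it is a group of Lie type over an infinite locally finite field, an alternating group, or an infinite-dimensional finitary classical group (special transvection, symplectic, unitary or orthogonal) over a locally finite field.

**(B)** [DM] Exactly one of the following holds: $G$ is finitary, of $1$-type, of $p$-type for a unique prime $p$, or of $\infty$-type.

**(C)** [M] If $G$ is of $p$-type, it has a Kegel cover in which each $L/O_p(L)$ is a central product of quasi-simple classical groups in characteristic $p$.

**(D)** [G], [LST]; see also [LT]. Let $Q_i$ be finite quasi-simple groups of Lie type, $\chi_i\neq1$ irreducible characters and $s_i\in Q_i$ non-central elements. Then $\hat\chi_i(s_i)\to0$ if the order of the field tends to infinity, or if the $Q_i$ are classical and the support of $s_i$ tends to infinity.

**(E)** [R] There are $b>0$ and $0<q<1$ such that, for $n>4$, every partition $\lambda$ of $n$ and every $\sigma\in \mathrm{Sym}(n)$ of support $s$,
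$$|\hat\chi^\lambda(\sigma)|\leq\max(q,\lambda_1/n,\lambda_1'/n)^{bs}.$$
In particular, if $\lambda_1\ge\lambda_1'$, $k=n-\lambda_1$ and $c=b(1-q)$, then
$$|\hat\chi^\lambda(\sigma)|\leq e^{-cks/n}.\tag{1}$$

## 3. Permutation characters and almost diagonal groups

The subgroups of $G$ form a compact subset of $\{0,1\}^G$. An *invariant random subgroup* is a conjugation invariant Radon probability measure $\mu$ on this set. It is *non-trivial* if it is not concentrated on the two subgroups $1$ and $G$. Put
$$\tau_\mu(g)=\mu\{H: g\in H\}.$$
On each finite subgroup, $\tau_\mu$ is a convex combination of functions $\mathrm{fix}(\cdot,Y)$, so it is a character. We call it a *permutation character*. The permutation characters form a compact convex set $\mathcal P$ containing $1$ and $\delta$.

Let $(L_i)$ be an exhaustion and let $Y_i$ be finite $L_i$-sets. The distributions of the stabilizer of a uniformly chosen point of $Y_i$ converge weakly to an invariant random subgroup. Hence
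$$\lim_i\mathrm{fix}(\cdot,Y_i)\in\mathcal P.\tag{2}$$

The following is the known direction of our criterion, cf. [PT].

**Lemma 3.1.** *If $\mu$ is non-trivial, then $\tau_\mu$ is non-trivial.*

*Proof.* Suppose that $\tau_\mu=a$ on $G\setminus\{1\}$. For a finite subgroup $L$, the continuous function $H\mapsto|H\cap L|/|L|$ has integral $a+(1-a)/|L|$. These functions decrease as $L$ grows. Their infimum is the indicator of the point $G$, since $G$ has no proper subgroup of finite index. As $\mu$ is Radon, $\mu\{G\}=a$. Thus the open set $\{H\neq G: g\in H\}$ is null for every $g\ne1$, and so is the union of these sets. $\square$

Call an orbit of a finite group *intermediate* if it is neither a single point nor regular.

**Proposition 3.2.** *Conditions a) and b) are equivalent. For countable $G$ they are equivalent to c).*

*a) $G$ has a non-trivial invariant random subgroup.*

*b) There are a finite subgroup $F$ and $\varepsilon>0$ such that every finite subgroup $L\supset F$ acts on a finite set in which the intermediate $F$-orbits contain a proportion at least $\varepsilon$ of the points.*

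*c) $G$ is the union of a chain of finite groups $L_n$, acting on finite sets $X_n$, with the following properties. The set $X_1$ has an intermediate orbit. As an $L_n$-set, $X_{n+1}$ is a disjoint union of copies of $X_n$ and a remainder of size $\varepsilon_n|X_{n+1}|$, where $\varepsilon_n<1$ and $\sum\varepsilon_n<\infty$.*

*Proof.* Given a), choose $F$ with $\varepsilon:=\mu\{H:1\ne H\cap F\neq F\}>0$. For $L\supset F$, the distribution of $H\cap L$ is an average of stabilizer distributions of transitive $L$-sets. One of these sets satisfies b). Conversely, the limit of the stabilizer distributions in b) gives mass at least $\varepsilon$ to the same open and closed set.

Condition c) implies b) with $F=L_1$, because copies of $X_1$ fill a proportion at least $\prod(1-\varepsilon_n)>0$ of every $X_n$.

Finally, assume a) and let $G=\bigcup L_n$ with $L_1=F$. Let $\nu_n$ be the distribution of $H\cap L_n$. By rational approximation, choose an $L_n$-set $X_n$ whose stabilizer distribution $\nu_n'$ satisfies
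$$(1-4^{-n})\nu_n\le\nu_n'\le(1+4^{-n})\nu_n.$$
The stabilizer distribution of $L_n$ on $X_{n+1}$ is then at least $(1-2\cdot4^{-n})\nu_n'$. Successively replace each $X_{n+1}$ by a multiple of itself so that $(1-2\cdot4^{-n})|X_{n+1}|/|X_n|$ is an integer. Then $X_{n+1}$ contains that many copies of $X_n$. $\square$

We call $G$ *almost diagonal* if it satisfies b). The term is adapted from [TT]. The action in b) can always be taken transitive, by passing to a suitable orbit.

The finitary case follows quickly from known results.

**Proposition 3.3.** *Let $G$ be finitary. If $G$ is alternating, or classical over a finite field, then $G$ is almost diagonal. Otherwise $G$ has no non-trivial character.*

*Proof.* In the first case let $V$ be the natural module, taken to be the permutation module over $\mathbb F_2$ if $G$ is alternating. A natural finite alternating or classical subgroup $F$ of large degree satisfies $|[V,F]|<|F|$, so it has no regular orbit on $V$. A finite group $L\supset F$ preserves a finite subspace on which $F$ acts non-trivially. At least half of the vectors of this subspace lie in intermediate $F$-orbits.

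In the remaining cases of (A), $G$ has an exhaustion by quasi-simple groups $L_i$ of Lie type over fields whose orders tend to infinity. Write the restriction of a character $\tau$ to $L_i$ as a convex combination of normalized irreducible characters, and let $a_i$ be the coefficient of $1$. By (D), $\tau(g)=\lim a_i$ for every $g\neq1$. $\square$

## 4. On the limits of primitive characters

In this section $G$ is not finitary. An irreducible character of a finite group is *primitive* if it is not induced from a proper subgroup.

**Proposition 4.1.** *Let $(L_i)$ be an exhaustion of $G$ and let $\chi_i$ be a primitive character of $L_i$. Then $\lim\hat\chi_i\in\mathcal P$.*

The proof rests on three lemmas. The first is a standard piece of Clifford theory. A module is *homogeneous* if it is a multiple of a simple module.

**Lemma 4.2.** *Let $V$ be a faithful complex module of a finite group $X$, with character $\chi$. Let $N$ be a normal subgroup for which $V$ is homogeneous, and let $g\in X$.*

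*a) If $W=N/Z(N)$ is abelian, then $|\hat\chi(g)|^2\le1/|[W,g]|$.*

*b) If $N$ is a central product of quasi-simple groups and $g$ moves $s$ of them, then $|\hat\chi(g)|\le2^{-s/2}$.*

*Proof.* Write $V=V_0\otimes V'$, where $N$ spans $\mathrm{End}\,V_0\otimes1$. Since $g$ normalizes this algebra, $g=u\otimes u'$ with $u,u'$ unitary. Hence $|\hat\chi(g)|\le|\mathrm{tr}\,u|/\dim V_0$.

a) The centre of $N$ acts by scalars. Every non-central element of $N$ is conjugate to a different scalar multiple of itself, so it has trace zero. Representatives of $W$ therefore form an orthogonal basis of $\mathrm{End}\,V_0$. Conjugation by $u$ is monomial in this basis and has trace $|\mathrm{tr}\,u|^2$. Thus $|\hat\chi(g)|^2\le|C_W(g)|/|W|=1/|[W,g]|$.

b) The space $V_0$ is a tensor product of simple modules for the quasi-simple factors, and $u$ permutes the tensor factors. A cycle of length $r\ge2$ on factors of dimension $d\ge2$ contributes at most $d^{1-r}\le2^{-r/2}$ to the absolute value of the normalized trace. $\square$

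For $\sigma\in \mathrm{Sym}(n)$, let $\pi_k(\sigma)$ be the proportion of injective $k$-tuples fixed by $\sigma$. If $\sigma$ has support $s$, then
$$0\le\pi_k(\sigma)\le(1-s/n)^k\le e^{-ks/n}.\tag{3}$$

**Lemma 4.3.** *Let $\lambda$ be a partition of $n$ and $k=n-\lambda_1$. Then $|\hat\chi^\lambda(\sigma)-\pi_k(\sigma)|\le8k/n$ for all $\sigma\in \mathrm{Sym}(n)$.*

*Proof.* We may assume $k\le n/4$ and $\sigma\neq1$. Let $\rho$ be $\lambda$ without its first row, and let $\theta$ be induced from the character $1\otimes\chi^\rho$ of $\mathrm{Sym}(n-k)\times \mathrm{Sym}(k)$. By Pieri's rule $\chi^\lambda$ is a constituent of $\theta$. The hook formula gives
$$\frac{\chi^\lambda(1)}{\theta(1)}=\prod_{j=1}^{k}\Big(1-\frac{\rho_j'}{n-k-j+1+\rho_j'}\Big)\ge1-\frac{2k}n.$$
Hence $|\hat\chi^\lambda(\sigma)-\hat\theta(\sigma)|\le4k/n$.

Now $\hat\theta(\sigma)$ is an average over all $k$-subsets $B$. A subset contributes $\hat\chi^\rho(\sigma|_B)$ if it is $\sigma$-invariant, and $0$ otherwise. Let $\Delta$ be the set of the $s$ points moved by $\sigma$. The subsets disjoint from $\Delta$ contribute $\pi_k(\sigma)$ in total.

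Condition on $|B\cap\Delta|=j\ge1$, and choose $x\in B\cap\Delta$ uniformly. Then $\sigma x\in B$ with probability $(j-1)/(s-1)\le j/s$. The mean of $|B\cap\Delta|$ is $ks/n$. So the invariant subsets meeting $\Delta$ have proportion at most $k/n$, and $|\hat\theta(\sigma)-\pi_k(\sigma)|\le k/n$. $\square$

**Lemma 4.4.** *Let $(L_i)$ be an exhaustion and let $V_i$ be simple complex $L_i$-modules with characters $\chi_i$. Assume that the image of $L_i$ in $GL(V_i)$ is a central product, possibly empty, of quasi-simple groups. Then $\tau=\lim\hat\chi_i$ belongs to $\mathcal P$.*

*Proof.* We omit the index $i$ on the factors. Let $Q_j$ be the quasi-simple factors of the image and $S_j=Q_j/Z(Q_j)$. The module $V_i$ is a tensor product of faithful simple $Q_j$-modules, with characters $\psi_j$. If $g$ acts as $\prod g_j$ with $g_j\in Q_j$, then
$$\hat\chi_i(g)=\prod_j\hat\psi_j(g_j).$$
Call $Q_j$ *alternating* if $Q_j\cong\mathrm{Alt}(n_j)$ with $n_j\ge8$.

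Suppose first that for almost all $i$ we can choose a non-alternating factor $Q_j$ so that the family $L_i\to S_j$ is faithful. We claim that $\tau=\delta$. Fix $g\neq1$. By Lemma 2.1 d), $Q_j$ is classical or is the double cover of an alternating group, and the support of $g$ tends to infinity. In the classical case $\hat\psi_j(g_j)\to0$ by (D).

In the case of a double cover, the image of $g$ in $S_j$ has bounded order. It therefore has $4t$ cycles of a common length $d\ge2$, with $t\to\infty$. Arrange them in $t$ arrays of size $4\times d$, so that $g$ shifts the columns cyclically. Let $W$ be the product of the Klein four-groups on the $td$ columns. Its preimage in $Q_j$ is a central product of quaternion groups. This is an extraspecial group whose central involution acts as $-1$, so it acts homogeneously. Since $|[W,g]|=4^{t(d-1)}$, Lemma 4.2 a) gives $|\hat\psi_j(g_j)|\le2^{-t}\to0$. The claim follows.

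Suppose now that no such choice exists. Then each element of $G$ maps, for almost all $i$, into the product of the alternating factors and the centre. By Lemma 2.1 b), the preimages of the product of the alternating factors form an exhaustion. We may thus assume that all factors are alternating.

Let $\psi_j$ be a constituent of the restriction of $\chi^{\lambda(j)}$. After transposing, we may assume that the first row of $\lambda(j)$ is at least as long as the first column. Put $k_j=n_j-\lambda(j)_1$. Let $Y_i$ be the product over $j$ of the sets of injective $k_j$-tuples from $\{1,\dots,n_j\}$. By (2), it suffices to show that $\tau=\lim\mathrm{fix}(\cdot,Y_i)$.

Fix $g\neq1$ and consider only those $j$ with $g_j\ne1$. If there are none, both functions equal $1$ at $g$. Otherwise let $s_j$ be the support of $g_j$. By Lemma 2.1 c), $\min_js_j\to\infty$. So for almost all $i$ every such $g_j$ has two cycles of equal length, and its class in $\mathrm{Sym}(n_j)$ does not split. Therefore
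$$\hat\chi_i(g)=\prod_j\hat\chi^{\lambda(j)}(g_j),\qquad\mathrm{fix}(g,Y_i)=\prod_j\pi_{k_j}(g_j).$$
Put $x_i=\sum_jk_js_j/n_j$. If $x_i\to\infty$, both products tend to zero by (1) and (3). If $x_i$ is bounded, Lemma 4.3 bounds their difference by
$$8\sum_j\frac{k_j}{n_j}\le\frac{8x_i}{\min_js_j}\longrightarrow0.\qquad\square$$

*Proof of Proposition 4.1.* Let $\tau=\lim\hat\chi_i$. Since $\delta\in\mathcal P$, we may fix $g\ne1$ with $\tau(g)\neq0$. Let $X$ be the image of $L_i$ in the corresponding representation. Denote by $Z$ its group of scalars, by $N$ its Fitting subgroup, and by $Q$ the central product of its components (the quasi-simple subnormal subgroups).

By primitivity, every normal subgroup of $X$ acts homogeneously. Hence every abelian normal subgroup lies in $Z$. The generalized Fitting subgroup $NQ$ contains its centralizer, so $C_X(NQ)=Z$. If $N$ had nilpotency class $r\ge3$, then $\gamma_{r-1}(N)$ would be a non-central abelian normal subgroup. Thus $Z(N)=Z$ and $W=N/Z$ is abelian.

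By Lemma 4.2 a), $|[W,g]|$ is bounded. So $g-1$ has bounded rank on each composition factor of the $X$-module $W$. By Lemma 2.1 c), $g$ acts trivially on all these factors for almost all $i$. The family of actions on the product of the factors is therefore trivial. The automorphisms of $N$ which act trivially on all factors of a normal series form a solvable group. By Lemma 2.1 b), the family $L_i\to\mathrm{Aut}\,N$ is trivial.

By Lemma 4.2 b), $g$ moves a bounded number of components. By Lemma 2.1 c), the family of actions on the set of components is trivial. Outer automorphism groups of finite simple groups are solvable. Hence every element of $G$ induces, for almost all $i$, an inner automorphism of each component modulo its centre, and so of each component.

Consequently every element of $G$ maps into $Q\,C_X(NQ)=QZ$ for almost all $i$. As $QZ/Q$ is abelian, the preimages of $Q$ form an exhaustion. Since $Q$ acts homogeneously, $\tau$ is a limit of the kind considered in Lemma 4.4. $\square$

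## 5. On the existence of non-trivial characters

**Theorem 5.1.** *Let $G$ be non-finitary and let $\tau\neq1$ be an indecomposable character of $G$. Then there is an invariant random subgroup $\mu$ with $\mu\{G\}=0$ such that*
$$|\tau(g)|\le\mu\{H:g\in H\}\quad\text{for all }g\in G.$$

*Proof.* Let $\Xi$ be the set of pairs $(H,\phi)$, where $H$ is a subgroup of $G$ and $\phi$ is a normalized positive definite class function on $H$, extended by zero to $G$. Each $\phi$ is positive definite on $G$. The space $\Xi$ is compact under pointwise convergence, and $G$ acts on it by conjugation.

For a finite subgroup $L$ write $\tau|_L=\sum c_\chi\hat\chi$, the sum being over irreducible characters. Each $\chi$ is induced from a primitive character $\psi$ of some subgroup $H\subset L$. Choose $\chi$ with probability $c_\chi$, and conjugate $(H,\hat\psi)$ by a uniformly chosen element of $L$. This defines an $L$-invariant probability measure $\nu_L$ on $\Xi$. The formula for induced characters gives $\tau(g)=\int\phi(g)\,d\nu_L$ for $g\in L$.

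Let $\nu$ be the weak limit of the $\nu_L$ along an exhaustion. It is $G$-invariant, and
$$\tau=\int_{H=G}\phi\,d\nu+\int_{H\neq G}\phi\,d\nu.\tag{4}$$
Its first marginal $\mu$ is an invariant random subgroup with $|\tau|\le\tau_\mu$. We are done if $a:=\mu\{G\}$ is zero.

Let $a>0$. If $(G,\phi)$ lies in the support of $\nu$, each of its neighbourhoods contains a pair $(H,\hat\psi)$ with $H$ finite and $\psi$ primitive. Index these pairs by the neighbourhoods. The groups $H$ then form an exhaustion, and $\hat\psi\to\phi$. By Proposition 4.1, $\phi\in\mathcal P$.

Both summands in (4) are positive definite class functions. As $\tau$ is indecomposable,
$$\tau=a^{-1}\int_{H=G}\phi\,d\nu\in\mathcal P.$$
Write $\tau=\tau_{\mu'}$. Since $\tau$ is indecomposable and different from $1$, we have $\mu'\{G\}=0$. Thus $\mu'$ has the required properties. $\square$

**Theorem 5.2.** *For an infinite simple locally finite group $G$ the following are equivalent:*

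*a) $G$ has a non-trivial character;*

*b) $G$ has a non-trivial invariant random subgroup;*

*c) $G$ is almost diagonal.*

*Proof.* By Lemma 3.1 and Proposition 3.2, it remains to derive b) from a). For finitary $G$ this follows from Proposition 3.3. Otherwise the Krein–Milman theorem gives an indecomposable character $\tau\neq1,\delta$. The measure of Theorem 5.1 has no mass at $G$. It is not concentrated at the subgroup $1$, because $\tau(g)\neq0$ for some $g\ne1$. $\square$

Call $G$ *locally semisimple* if every finite subgroup lies in a finite subgroup which is a central product of quasi-simple groups.

**Theorem 5.3.** *If $G$ is locally semisimple and not finitary, then every character of $G$ is a permutation character.*

*Proof.* Let $\tau$ be a character, and take an exhaustion by central products $L$ of quasi-simple groups. In the proof of Theorem 5.1, let $\nu_L$ instead give mass $c_\chi$ to $(L,\hat\chi)$. The limit $\nu$ is supported on pairs $(G,\phi)$, and each such $\phi$ lies in $\mathcal P$ by Lemma 4.4. Hence $\tau=\int\phi\,d\nu\in\mathcal P$. $\square$

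## 6. Groups of $1$-type, $p$-type and $\infty$-type

**Theorem 6.1.** *An infinite simple locally finite group has a non-trivial character if and only if it is one of the following:*

*a) an alternating group, or a finitary classical group over a finite field;*

*b) a group of $1$-type;*

*c) an almost diagonal group of $\infty$-type.*

*In particular, a group of $p$-type has no non-trivial character and no non-trivial invariant random subgroup.*

We need a fact which is essentially contained in [DM].

**Lemma 6.2.** *Let $(L_i)$ be an exhaustion with a faithful family of surjections $L_i\to\mathrm{Alt}(\Omega_i)$. If every finite subgroup has a regular orbit on $\Omega_i$ for almost all $i$, then $G$ is of $\infty$-type.*

*Proof.* Let $E\subset G$ be finite and let $S\supset E$ be any non-abelian finite simple group. Applying the hypothesis to a large finite overgroup of $E$, we find $i$ such that $E\subset L_i$ has at least $[S:E]$ regular orbits on $\Omega_i$. Identify the union $\Delta$ of $[S:E]$ of them with the $E$-set $S$.

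Let $S$ act by left multiplication on $\Delta$ and trivially elsewhere. These permutations are even, since $S$ is perfect. Together with the image of $E$ they generate a group which preserves $\Delta$ and induces $S$ on it. The preimage of this group in $L_i$ contains $E$ and maps onto $S$, injectively on $E$. $\square$

*Proof of Theorem 6.1.* By (B), Proposition 3.3 and Theorem 5.2, we must show that groups of $1$-type are almost diagonal and that groups of $p$-type are not.

Let $G$ be of $1$-type. The pairs with alternating factor in any Kegel cover form a Kegel cover, since otherwise the remaining pairs would. So we have an exhaustion with a faithful family of surjections $L_i\to\mathrm{Alt}(\Omega_i)$. By Lemma 6.2 and (B), some finite subgroup $F$ has no regular orbit on $\Omega_i$ for almost all $i$.

Let $\beta>0$ be the proportion of points of $\Omega_i$ moved by $F$, and let $m=\lfloor1/\beta\rfloor$. The tuples in $\Omega_i^m$ with exactly one coordinate moved by $F$ lie in intermediate $F$-orbits. Their proportion is
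$$m\beta(1-\beta)^{m-1}\ge\frac1{2e}.$$
Hence $G$ is almost diagonal.

Now let $G$ be of $p$-type, and take an exhaustion $(L_i)$ as in (C). Fix $g_0\neq1$. Call a quasi-simple factor of $L_i/O_p(L_i)$ *active* if $g_0$ has non-trivial image in its simple quotient. Let $A_i$ be the preimage in $L_i$ of the product of the active factors, and let $K_i$ be the last term of the derived series of $A_i$. The element $g_0$ is central in $L_i/A_i$. By Lemma 2.1 a) and b), both $(A_i)$ and $(K_i)$ are exhaustions.

Let $g\ne1$. By Lemma 2.1 a), for almost all $i$ the image of $g$ is non-trivial in the simple quotient of every active factor. The quotient of $K_i$ by the normal closure of $g$ is then a perfect $p$-group, hence trivial. Thus $g$ normally generates $K_i$ for almost all $i$.

Suppose that $G$ is almost diagonal, with $F$ and $\varepsilon$ as in Proposition 3.2 b). Then there are an element $g\in F\setminus\{1\}$ and, for almost all $i$, transitive $K_i$-sets $Y_i$ with
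$$|Y_i|>1,\qquad \mathrm{fix}(g,Y_i)\ge\varepsilon/|F|.\tag{5}$$
Passing to a system of blocks does not decrease the proportion of fixed points, so we may assume that $Y_i$ is primitive. Since $g$ normally generates $K_i$, it acts non-trivially on $Y_i$. The family of actions is therefore faithful, and $|Y_i|\to\infty$.

Assume that $O_p(K_i)$ acts non-trivially on $Y_i$ for almost all $i$. Then the image of $K_i$ has an elementary abelian regular normal subgroup $W_i$. As $g$ has a fixed point, $\mathrm{fix}(g,Y_i)=1/|[W_i,g]|$. By (5), the rank of $g-1$ on $W_i$ is bounded, and it is non-zero. This contradicts Lemma 2.1 c).

Hence the action factors through the product of the active factors. The trivial character occurs once in its permutation character. Every other constituent is a tensor product involving a non-trivial irreducible character of an active factor. By Lemma 2.1 c) and (D), the normalized values of these constituents at $g$ tend to zero uniformly. So $\mathrm{fix}(g,Y_i)\to0$, contradicting (5). $\square$

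**Example 6.3.**

a) Let $L_1=\mathrm{Alt}(5)$ and $L_{n+1}=\mathrm{Alt}(L_n)$, with the regular embeddings. The union is simple, and it is of $\infty$-type by Lemma 6.2. Each $g\neq1$ acts without fixed points on $L_n$ for large $n$. By (1) and Lemma 4.3, every irreducible character $\chi\ne1$ of $L_{n+1}$ then satisfies
$$|\hat\chi(g)|\le\max_{k\ge1}\min\big(8k/|L_n|,\,e^{-ck}\big)\longrightarrow0.$$
So this group has no non-trivial character, in agreement with [TT] and [T].

b) Let $L_1=SL_2(5)$ and $L_{n+1}=L_n\wr\mathrm{Alt}(m_n)$, where $m_n=(2^n+1)|L_n|$. All these groups are perfect. Embed $L_n$ in $L_{n+1}$ by
$$x\mapsto(x,\dots,x,1,\dots,1;\rho(x)).$$
Here $x$ occupies the first $2^n|L_n|$ coordinates, while $\rho$ fixes these coordinates and permutes the others regularly. An element outside the base group normally generates $L_{n+1}$, so the union $G$ is simple. It is of $\infty$-type by Lemma 6.2.

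Let $V_1$ be a faithful two-dimensional $L_1$-module, and let $V_{n+1}=V_n^{\oplus m_n}$ with the natural action of the wreath product. The characters $\chi_n$ of these modules satisfy
$$\hat\chi_{n+1}(x)=(1+2^{-n})^{-1}\hat\chi_n(x)\quad\text{for }x\in L_n\setminus\{1\}.$$
Their limit is a character of $G$ which is negative at the central involution of $L_1$. Hence $G$ has a non-trivial character, and is almost diagonal. Moreover, some indecomposable character of $G$ is negative at this involution, and so is not a permutation character. Therefore the inequality in Theorem 5.1 cannot be replaced by an equality, and local semisimplicity cannot be dropped from Theorem 5.3.

The groups in a) and b) have the same type, and both contain every finite group. They are distinguished by the embeddings between their finite subgroups.
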